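\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}^1}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mres}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1.} (#2)}

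\title[Line energies for the eikonal equation]{Lower semicontinuity of line energies: \\ Lorentz transforms of the Jin-Kohn entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the energy $\int_{J_m}|m^+-m^-|^p\dd\cH$ of planar divergence-free unit vector fields is lower semicontinuous in $L^1$ for every $p\in[1,3]$, as conjectured by Ambrosio, De~Lellis, and Mantegazza. We show that this energy controls the local $B^{1/p}_{p,\infty}$ seminorm (the total variation if $p=1$), and we deduce that for $p<3$ minimizers exist without relaxation. The method covers a class of non-homogeneous costs. Some of these disprove the conjecture that the distance function minimizes every lower semicontinuous line energy on convex domains.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thin ferromagnetic films, smectic liquid crystals, and blistered coatings form patterns made of regular regions separated by narrow walls. In a sharp-interface description, the state of such a system is a field $m\colon\Omega\subset\RR^2\to\RR^2$ solving the eikonal equation
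\begin{equation}\label{eq:eikonal}
|m|=1\ \text{ a.e.\ in }\Omega\,,\qquad \dv m=0\ \text{ in }\mathcal D'(\Omega)\,.
\end{equation}
The walls form the jump set $J_m$, and they carry the \emph{line energy}
\begin{equation}\label{def:If}
I_f(m,\Omega):=\int_{J_m}f(|m^+-m^-|)\dd\cH\,.
\end{equation}
We write $I_p$ if $f(t)=t^p$. The exponent $p=3$ comes from the Aviles-Giga functional \cite{AG87,JK}, and $p=2$ from Bloch walls \cite{IM11}. A line energy can be an $L^1$ variational limit only if it is lower semicontinuous, that is, if no wall can be replaced by a cheaper microstructure. The cross-tie wall \cite{ARS} shows that this is a real restriction.

In 1999 Ambrosio, De~Lellis, and Mantegazza \cite{ADM} showed that $I_p$ is not lower semicontinuous for $p>3$. They conjectured that it is for $1\le p\le3$, in the sense that it agrees with its $L^1$ relaxation on $BV$ solutions of \eqref{eq:eikonal}. The case $p=3$ is due to Aviles and Giga \cite{AG99}. Ignat and Merlet \cite{IM12} proved the case $p=2$. They also covered the other exponents for configurations whose jumps are all smaller than $\sqrt2$, and obtained compactness results and minimizers for relaxed energies. Bochard and Monteil \cite{BM} showed that lower semicontinuity fails for $0<p<1$. To our knowledge, the conjecture has remained open for every $p\in[1,2)\cup(2,3)$. The main goal of this paper is to prove it.

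A second question, raised in \cite{IM12} and stated as Conjecture~2 in \cite{BM}, concerns minimizers. It asserts that if $\Omega$ is convex and $I_f$ is lower semicontinuous, then $\nabla^\perp\dist(\cdot,\de\Omega)$ minimizes $I_f$ among fields tangent to $\de\Omega$. Positive results are known for the cubic cost on ellipses and stadiums \cite{JK,IM12,Mar}. The known counterexamples to minimality use either a non-convex domain \cite{IM12} or an energy which is not lower semicontinuous \cite{ADM,BM}.

Our formulation mirrors the way in which Cicalese, Forster, and Orlando \cite[Section~3]{CFO} define the limit of the $J_1$-$J_2$-$J_3$ spin model. They put a norm on the entropies of \cite{DKMO} and take the supremum of the entropy productions over its unit ball. They then identify this supremum on the jump set by exhibiting an extremal entropy for each wall. (Suprema of entropy productions go back to \cite{AG99,ADM}, and general families of entropies were used to generate line energies in \cite{IM12}.) We use a similar scheme with a seminorm $\|\cdot\|_f$ adapted to the cost. It produces a lower semicontinuous functional $H_f$ with $H_f\le I_f$ on $BV$. The problem is then to find the extremal entropies.

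They come from a symmetry, which we first describe heuristically. Locally $m=\nabla^\perp u$ with $|\nabla u|=1$, and the graph of $u$ is a null surface for the metric $\mathrm dx_1^2+\mathrm dx_2^2-\mathrm du^2$. Hence the Lorentz group acts on solutions, a classical fact (see, e.g., \cite{FS}). Let $2\sigma=|m^+-m^-|$. Then $\sigma\dd\cH$ is the Lorentzian length of the wall, lifted to the graph, and is invariant. The chord $[m^-,m^+]$ is a geodesic in the Klein model of the hyperbolic plane, and its distance $\rho$ from the origin satisfies $\sigma=1/\cosh\rho$. Therefore
\[
I_p(m,\Omega)=2^p\int_{J_m}(\cosh\rho)^{1-p}\,\sigma\dd\cH\,.
\]
A Lorentz transformation only moves the point from which $\rho$ is measured. So the cubic energy stays lower semicontinuous if the origin is moved by any distance $\rho_1$. By the triangle inequality, the new density is at most $\cosh^{-2}((\rho-\rho_1)_+)$. For $1\le p\le3$, multiples of these functions touch $(\cosh\rho)^{1-p}$ from below at every point. Thus the extremal entropies should be Lorentz transforms of the cubic entropy of Jin and Kohn \cite{JK}.

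Our results hold for the costs in Definition~\ref{def:admissible}, which include $t^p$ for $1\le p\le3$. In Theorem~\ref{thm:main}-\textit{i)} we prove compactness through the estimate
\[
\int_{U}|m(x+z)-m(x)|^p\dd x\le C|z|\big(I_p(m,\Omega)+1\big)\,,\qquad U\subset\subset\Omega\,,\ |z|\text{ small}.
\]
In Theorem~\ref{thm:main}-\textit{ii)} we prove that
\[
I_f(m,\Omega)\le\liminf_n I_f(m_n,\Omega)\qquad\text{if }m_n\to m\text{ in }L^1_{\rm loc}\,.
\]
Here the fields $m_n$ may be in $BV$ or in $B^{1/q}_{q,\infty}$ with $q<3$, and nothing is assumed on $m$. In Theorem~\ref{thm:main}-\textit{iii)} we deduce that for $p<3$ the integral $I_p$ itself has minimizers. Finally, Theorem~\ref{thm:convex} disproves the second conjecture with a cost whose ratio to $t^3$ is arbitrarily close to one. We do not decide that conjecture for the power costs.

Let us indicate the further ingredients. The compactness proof in Section~\ref{sec:compactness} uses an interaction identity of the kind introduced by Varadhan and developed in \cite{GP,GJO}. Ghiraldin and Lamy \cite{GL} used such an identity to obtain the $B^{1/3}_{3,\infty}$ estimate for \eqref{eq:eikonal}. The new point is a singular kernel whose entropies remain bounded in the seminorm of $t^p$, down to $p=1$. The liminf inequality is proved in Section~\ref{sec:liminf}, and within $BV$ the argument is elementary. To go beyond $BV$ we use a theorem of Lamy and Marconi \cite{LM} on odd entropies, which the Lorentz symmetry extends to all entropies. The counterexample is built in Section~\ref{sec:convex}.

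One might instead try to obtain $I_p$ as the $\Gamma$-limit of an Aviles-Giga energy with potential $|1-|m|^2|^{p-1}$; see \cite{ADM,IMo} for these energies. Remark~\ref{rmk:diffuse} shows that this is impossible for $1<p<2$.

\section{Preliminaries and the line energies}

\subsection{Basic notation}
Throughout, $\Omega\subset\RR^2$ is open and bounded. We identify $\RR^2$ with $\mathbb C$ and write $a^\perp=(-a_2,a_1)$, $a\otimes a'=(a_ia'_j)_{ij}$, and $\TT=\RR/2\pi\mathbb Z$. The symbol $\bigvee$ denotes the least upper bound of a family of non-negative measures \cite[Definition~1.68]{AFP}. The value of a constant $C$ may change from line to line.

\subsection{\texorpdfstring{$BV$}{BV} and Besov solutions}
Let $\cS(\Omega)$ be the set of solutions of \eqref{eq:eikonal}. It is closed in $L^1$. For $1\le p\le3$, let $\cS_p(\Omega)$ be the set of $m\in\cS(\Omega)$ such that
\[
\int_U|m(x+z)-m(x)|^p\dd x=O(|z|)\quad\text{as }z\to0\,,\qquad\text{for every }U\subset\subset\Omega\,.
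\]
This means $m\in BV_{\rm loc}$ if $p=1$, and $m\in B^{1/p}_{p,\infty,\rm loc}$ if $p>1$. An equivalent condition is
\begin{equation}\label{eq:double}
\iint_{\{x,y\in U,\ |x-y|<r\}}|m(x)-m(y)|^p\dd x\dd y=O(r^3)\quad\text{as }r\to0\,,\qquad\text{for every }U\subset\subset\Omega\,.
\end{equation}
One implication follows by integrating in $z$. For the other, insert $m(y)$ in the difference and average over $y\in B_{|z|}(x)$. The sets $\cS_p(\Omega)$ increase with $p$, and we put
\[
\cS_*(\Omega):=\bigcup_{1\le p<3}\cS_p(\Omega)\,.
\]

\subsection{Jumps of fields with vanishing divergence}
The approximate jump set $J_m$, its normal $\nu_m$, and the traces $m^\pm$ are defined for every $L^1_{\rm loc}$ function \cite[Definition~3.67]{AFP}. Hence \eqref{def:If} makes sense on all of $\cS(\Omega)$. A blow-up shows that $m^\pm\in\Sp$ and $m^+\cdot\nu_m=m^-\cdot\nu_m$ on $J_m$. Up to changing the sign of the normal and the order of the traces, every jump is therefore of the form
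\begin{equation}\label{eq:wall}
a^\pm=c\,\nu\pm\sigma\nu^\perp\,,\qquad \nu\in\Sp\,,\quad c=\cos\theta\,,\quad\sigma=\sin\theta\,,\quad\theta\in(0,\tfrac\pi2]\,.
\end{equation}
We call this the \emph{wall} $(\nu,\theta)$. Its size is $t=|a^+-a^-|=2\sigma$.

\subsection{Assumptions on the cost}

\begin{definition}\label{def:admissible}
Given $f\colon(0,2]\to(0,\infty)$, define $h\colon[0,1)\to(0,\infty)$ by
\begin{equation}\label{def:h}
f(t)=\frac{t^3}{h(c)^2}\,,\qquad t=2\sqrt{1-c^2}\,.
\end{equation}
The cost $f$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $f(t)/t$ is non-decreasing or, equivalently, $h(c)/\sqrt{1-c^2}$ is non-decreasing;
\item[(A2)] $h$ is concave and non-increasing.
\end{itemize}
\end{definition}

An admissible cost is continuous and satisfies $f(t)\ge t^3/h(0)^2$. For $f(t)=t^p$ we have $h(c)=(4-4c^2)^{(3-p)/4}$. Thus $t^p$ is admissible if and only if $1\le p\le3$. From now on $f$ is admissible.

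\section{Entropies and the functional \texorpdfstring{$H_f$}{Hf}}\label{sec:entropies}

\begin{definition}
A map $\Phi\in C^\infty(\Sp;\RR^2)$ is an \emph{entropy} if $e^{is}\cdot\frac{\mathrm d}{\mathrm ds}\Phi(e^{is})=0$ for all $s$. We let $\Ent$ be the space of entropies. With $a^\pm$ as in \eqref{eq:wall}, we set
\[
\Lambda_\Phi(\nu,\theta):=\big(\Phi(a^+)-\Phi(a^-)\big)\cdot\nu\,,\qquad
\|\Phi\|_f:=\sup_{(\nu,\theta)}\frac{|\Lambda_\Phi(\nu,\theta)|}{f(2\sin\theta)}\,.
\]
\end{definition}

The entropies are exactly the maps
\[
\Phi_\varphi(e^{is}):=\varphi(s)\,e^{is}+\varphi'(s)\,ie^{is}\,,\qquad\varphi\in C^\infty(\TT)\,,
\]
and $\varphi(s)=\Phi_\varphi(e^{is})\cdot e^{is}$. With $\lambda:=\varphi+\varphi''$ we have $\frac{\mathrm d}{\mathrm ds}\Phi_\varphi(e^{is})=\lambda(s)\,ie^{is}$, so that
\begin{equation}\label{eq:flux}
\Lambda_{\Phi_\varphi}(e^{i\phi},\theta)=-\int_0^\theta\big(\lambda(\phi+s)-\lambda(\phi-s)\big)\sin s\dd s\,.
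\end{equation}
In particular $|\Lambda_\Phi|\le C_\Phi\sigma^3$, and $\|\cdot\|_f$ is a finite seminorm on $\Ent$. It is invariant under $\Phi\mapsto\mathsf R\,\Phi(\mathsf R^{-1}\cdot)$ for rotations $\mathsf R$. Conversely, a smooth map with $\Lambda_\Phi(\nu,\theta)=o(\theta)$ for all $\nu$ is an entropy, as one sees by differentiating at $\theta=0$.

For $m\in\cS(\Omega)$ we define
\begin{equation}\label{def:H}
H_f(m,\Omega):=\sup\sum_{j=1}^N\int_\Omega\Phi_j(m)\cdot\nabla\zeta_j\dd x\,.
\end{equation}
The supremum runs over $N\in\mathbb N$, over $\Phi_j\in\Ent$ with $\|\Phi_j\|_f\le1$, and over $\zeta_j\in C_c^\infty(\Omega)$ with $\sum_j|\zeta_j|\le1$. As a supremum of continuous functionals, $H_f$ is lower semicontinuous in $L^1_{\rm loc}$. If $H_f(m,\Omega)<\infty$, then every $\dv\Phi(m)$ is a finite measure, and by inner regularity
\begin{equation}\label{def:mu}
H_f(m,\Omega)=\mu_f(\Omega)\,,\qquad\text{where}\quad\mu_f:=\bigvee_{\|\Phi\|_f\le1}|\dv\Phi(m)|\,.
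\end{equation}
For $f(t)=t^p$ we write $\|\cdot\|_p$, $H_p$, and $\mu_p$.

We shall use the following known results.

\begin{theorem}\label{thm:known}
Let $m\in\cS(\Omega)$.
\begin{itemize}
\item[(a)] \textup{(\cite[Theorem~1]{DLO})} Assume that $\dv\Phi(m)$ is a locally finite measure for all $\Phi\in\Ent$. Then $J_m$ is $\sigma$-finite for $\cH$, and for all $\Phi\in\Ent$
\begin{equation}\label{eq:jump part}
\dv\Phi(m)\mres J_m=\big(\Phi(m^+)-\Phi(m^-)\big)\cdot\nu_m\,\cH\mres J_m\,.
\end{equation}
Moreover, $|\dv\Phi(m)|$ vanishes on Borel subsets of $\Omega\setminus J_m$ that are $\sigma$-finite for $\cH$.
\item[(b)] \textup{(\cite[Proposition~3.10]{GL})} The assumption of \textup{(a)} holds if $m\in\cS_3(\Omega)$.
\item[(c)] \textup{(\cite[Theorem~1.1]{LM})} If $m\in\cS_*(\Omega)$ and $\Phi\in\Ent$ is odd, then $|\dv\Phi(m)|(\Omega\setminus J_m)=0$.
\end{itemize}
\end{theorem}

We now introduce the action of a Lorentz boost on entropies. For $b\in(-1,1)$, $a\in\Sp$, and $v\in\RR^2$ we set $\gamma:=(1-b^2)^{-1/2}$ and
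\[
M_b(a):=\frac{\big(\gamma(a_1-b),\,a_2\big)}{\gamma(1-ba_1)}\,,\qquad
A_b(a)v:=\big(\gamma(v_1-b\,a\cdot v),\,v_2\big)\,.
\]
The identity
\begin{equation}\label{eq:lorentz}
1-c^2+\gamma^2(c-b)^2=\gamma^2(1-bc)^2\qquad(c\in\RR)
\end{equation}
shows that $M_b(a)\in\Sp$. The map $M_b$ is a diffeomorphism of $\Sp$ with inverse $M_{-b}$. The matrix $A_b(a)$ has determinant $\gamma(1-ba_1)>0$. Substituting $a_2v_2=a\cdot v-a_1v_1$, we also find that
\begin{equation}\label{eq:MA}
M_b(a)\cdot A_b(a)v=\gamma(a\cdot v-bv_1)\,.
\end{equation}
The \emph{Lorentz transform} of $\Phi\in\Ent$ is
\[
\Phi^b(a):=A_b(a)^T\,\Phi(M_b(a))\,.
\]

\begin{lemma}\label{lem:boost}
Given a wall \eqref{eq:wall}, let $\tilde\nu:=(\gamma(\nu_1-bc),\nu_2)$. Then
\begin{equation}\label{eq:nu tilde}
|\tilde\nu|^2=\sigma^2+\gamma^2(c-b\nu_1)^2\,.
\end{equation}
The points $M_b(a^\pm)$ are the traces of a wall with normal $\pm\tilde\nu/|\tilde\nu|$ and size $2\sigma/|\tilde\nu|$. For $\Phi\in\Ent$ we have $\Phi^b\in\Ent$ and
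\begin{equation}\label{eq:boosted flux}
\Lambda_{\Phi^b}(\nu,\theta)=\big(\Phi(M_b(a^+))-\Phi(M_b(a^-))\big)\cdot\tilde\nu\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $a^\pm\cdot\nu=c$, we have $A_b(a^+)\nu=A_b(a^-)\nu=\tilde\nu$. This gives \eqref{eq:boosted flux}. Let $\tilde c:=\gamma(c-b\nu_1)$. Expanding the squares, we get $|\tilde\nu|^2-\tilde c^{\,2}=1-c^2$, which is \eqref{eq:nu tilde}. By \eqref{eq:MA}, the distinct points $M_b(a^\pm)\in\Sp$ lie on the line $\{a\cdot\tilde\nu=\tilde c\}$. Their distance is therefore $2(1-\tilde c^{\,2}/|\tilde\nu|^2)^{1/2}=2\sigma/|\tilde\nu|$. For fixed $b$ the matrices $A_b(a)$ are uniformly invertible, so $|\tilde\nu|$ is bounded away from zero. Hence $|\Lambda_{\Phi^b}|\le C\sigma^3$, and $\Phi^b$ is an entropy.
\end{proof}

\begin{proposition}\label{prop:H below I}
Let $m\in\cS_*(\Omega)$. Then $\dv\Phi(m)$ is given by the right-hand side of \eqref{eq:jump part} for every $\Phi\in\Ent$. Consequently,
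\[
H_f(m,\Omega)\le I_f(m,\Omega)\,.
\]
\end{proposition}

\begin{proof}
The inequality follows from the first claim and the definition of $\|\cdot\|_f$. We treat $BV$ fields separately, since they do not require Theorem~\ref{thm:known}.

\step{1}{$BV$ fields.} Extend $\Phi$ smoothly to $\RR^2$ so that $\Phi(re^{is})=\Phi(e^{is})+(r-1)\lambda(s)e^{is}$ for $r$ close to $1$. Then $\mathrm D\Phi(e^{is})=\lambda(s)\,\mathrm{Id}$. By the chain rule \cite[Theorem~3.96]{AFP}, the diffuse part of $\dv\Phi(m)$ is a bounded function times the diffuse part of $\dv m$. Hence it vanishes, and the jump part is \eqref{eq:jump part}.

\smallskip
Now let $m\in\cS_p(\Omega)$ with $p<3$, and fix a ball $B\subset\subset\Omega$. By Theorem~\ref{thm:known}(a),(b), it suffices to show that
\begin{equation}\label{eq:concentration}
|\dv\Phi(m)|(B\setminus J_m)=0\,.
\end{equation}

\step{2}{Lorentz transforms of odd entropies.} Write $m=(\de_2u,-\de_1u)$ in $B$, where $u$ is $1$-Lipschitz. The map $T(x):=(x_1,\gamma(x_2-bu(x)))$ is bi-Lipschitz from $B$ onto an open set. It satisfies $\det\mathrm DT>0$ and $\operatorname{cof}\mathrm DT=A_b(m)$ a.e. Set $\tilde m:=M_b\circ m\circ T^{-1}$. For Lipschitz functions $\zeta$ with compact support in $T(B)$, a change of variables gives
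\begin{equation}\label{eq:piola}
\int_{T(B)}\Phi(\tilde m)\cdot\nabla\zeta\dd y=\int_B\Phi^b(m)\cdot\nabla(\zeta\circ T)\dd x\,.
\end{equation}
For $\Phi(a)=a$, \eqref{eq:MA} yields $\Phi^b(a)=\gamma(a-be_1)$, so that $\dv\tilde m=0$. Condition \eqref{eq:double} is preserved by bi-Lipschitz changes of variables and by composition with $M_b$. Thus $\tilde m\in\cS_p(T(B))$.

If $\Phi$ is odd, Theorem~\ref{thm:known} shows that $\dv\Phi(\tilde m)$ is concentrated on a set that is $\sigma$-finite for $\cH$. By \eqref{eq:piola}, $\dv\Phi^b(m)\mres B$ is the image of this measure under $T^{-1}$, so it has the same property. By Theorem~\ref{thm:known}(a), $\Phi^b$ satisfies \eqref{eq:concentration}.

\step{3}{All entropies.} Let $V$ be the space of $\varphi\in C^\infty(\TT)$ such that $\Phi_\varphi$ satisfies \eqref{eq:concentration}. By the closed graph theorem, $\varphi\mapsto\dv\Phi_\varphi(m)\mres B$ is continuous from $C^\infty(\TT)$ to the Banach space of finite measures. Hence $V$ is closed.

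If $\varphi$ is $\pi$-periodic, then $\Phi_\varphi$ is odd. By Step~2, $V$ then contains $\varphi$ and
\[
\varphi^b(s):=(\Phi_\varphi)^b(e^{is})\cdot e^{is}=\gamma(1-b\cos s)\,\varphi(s_b)\,,\qquad\text{where }e^{is_b}=M_b(e^{is})\,.
\]
Since $\de_bs_b=\sin s$ at $b=0$, it also contains $\de_b\varphi^b|_{b=0}=\varphi'\sin s-\varphi\cos s$. We apply this to $\varphi=e^{ijs}$, treating real and imaginary parts separately. For every even $j$ we obtain
\[
e^{ijs}\in V\,,\qquad(j-1)\,e^{i(j+1)s}-(j+1)\,e^{i(j-1)s}\in V\,.
\]
The functions $\cos s$ and $\sin s$ generate constant entropies and belong to $V$. By induction $V$ contains all trigonometric polynomials, and therefore $V=C^\infty(\TT)$.
\end{proof}

\section{Statement of the main results}

\subsection{List of symbols}
\begin{itemize}
\item $\cS(\Omega)$ is the set of solutions of \eqref{eq:eikonal}.
\item $\cS_1(\Omega)$ consists of the $BV_{\rm loc}$ solutions, and $\cS_p(\Omega)$, $p>1$, of the $B^{1/p}_{p,\infty,\rm loc}$ solutions. Their union over $p<3$ is $\cS_*(\Omega)$.
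\item $c=\cos\theta$, $\sigma=\sin\theta$, and $t=2\sigma$ are the parameters of the wall \eqref{eq:wall}.
\item $h$ is the function associated to the cost $f$ by \eqref{def:h}.
\item $I_f$ is the line energy \eqref{def:If}, and $H_f$ is the functional \eqref{def:H}.
\item $\Phi^b$ is the Lorentz transform of $\Phi$, and $\gamma=(1-b^2)^{-1/2}$.
\end{itemize}

\subsection{The main results}

\begin{theorem}\label{thm:main}
Let $f$ be admissible. Let $p\in[1,3]$ and $\kappa>0$ be such that $f(t)\ge\kappa t^p$ (the choice $p=3$ is always possible).
\begin{enumerate}
\item[i)] (Compactness) There is $C=C(p,\kappa)$ such that
\begin{equation}\label{eq:besov}
\int_\Omega\zeta(x)\,|m(x+z)-m(x)|^p\dd x\le C|z|\big(I_f(m,\Omega)+\|\nabla\zeta\|_{L^1}\big)
\end{equation}
for all $m\in\cS_*(\Omega)$, $\zeta\in C_c^\infty(\Omega;[0,1])$, and $|z|<\dist(\supp\zeta,\de\Omega)$. Every sequence in $\cS_*(\Omega)$ with bounded energy has a subsequence converging in $L^1(\Omega)$ to an element of $\cS_p(\Omega)$.
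\item[ii)] (liminf inequality) If $m_n\in\cS_*(\Omega)$ and $m_n\to m$ in $L^1_{\rm loc}(\Omega)$, then
\[
I_f(m,\Omega)\le\liminf_nI_f(m_n,\Omega)\,.
\]
\item[iii)] (Existence of minimizers) Assume that $p<3$. Let $\mathcal C\subset\cS(\Omega)$ be closed in $L^1$ and contain a field of $\cS_*(\Omega)$ with finite energy. Then $I_f(\cdot,\Omega)$ attains its minimum over $\mathcal C\cap\cS_*(\Omega)$, and the minimizers belong to $\cS_p(\Omega)$.
\end{enumerate}
\end{theorem}

Together with the counterexamples in \cite{ADM} for $p>3$ and in \cite{BM} for $p<1$, part \textit{ii)} gives the complete answer for power costs.

\begin{corollary}\label{cor:ADM}
Let $p>0$. The functional $I_p(\cdot,\Omega)$ is $L^1$-lower semicontinuous on $\cS(\Omega)\cap BV(\Omega;\RR^2)$ for every $\Omega$ if and only if $1\le p\le3$.
\end{corollary}

\begin{theorem}\label{thm:convex}
For every $\delta>0$ there exist an admissible cost with $t^3\le f(t)\le(1+\delta)t^3$, a convex quadrilateral $\Omega$, and a continuous piecewise affine function $u$ such that $|\nabla u|=1$ a.e., $u=0$ on $\de\Omega$, and
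\[
I_f(\nabla^\perp u,\Omega)<I_f\big(\nabla^\perp\dist(\cdot,\de\Omega),\Omega\big)\,.
\]
The two fields have the same trace on $\de\Omega$.
\end{theorem}

By Theorem~\ref{thm:main}-\textit{ii)} this energy is lower semicontinuous. Hence \cite[Conjecture~2]{BM} is false.

\begin{remark}
In \textit{iii)} one may take for $\mathcal C$ the fields tangent to $\de\Omega$, that is, those whose extension by zero is divergence-free. For $f(t)=t$, estimate \eqref{eq:besov} bounds the whole derivative of a $BV$ solution locally in terms of its jump part, and the minimizers are in $BV_{\rm loc}$.
\end{remark}

\begin{remark}\label{rmk:diffuse}
Let $1<p<2$ and $E_\e(m):=\int_\Omega\e|\nabla m|^2+\e^{-1}|1-|m|^2|^{p-1}\dd x$ for $\dv m=0$. One-dimensional profiles predict a multiple of $I_p$ in the limit. However, no positive multiple of $I_p$ lies below the $\Gamma$-liminf of $E_\e$.

To see this, let $\Omega=(0,1)\times(-1,1)$ and $\eta>0$. Fix a smooth $\psi_0$ with $\psi_0(s)=|s|$ for $|s|\ge1$. Since $p-1<1$, there is a smooth $1$-periodic $\vartheta$ with $\int_0^1|1-\vartheta'|^{p-1}\dd s\le\eta^2$: take for $1-\vartheta'$ a narrow bump of mass one. For $N\in\mathbb N$ and $\ell:=\e\sigma^{2-p}/\eta$, set
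\[
\psi(y):=\psi_0(y_2)+\frac{1-\psi_0'(y_2)^2}{2N}\,\vartheta(Ny_1)\,,\qquad
u_\e(x):=cx_1+\sigma\ell\,\psi\Big(\frac{\sigma x_1}{\ell},\frac{x_2}{\ell}\Big)\,.
\]
As $\e\to0$, the fields $\nabla^\perp u_\e$ converge to a single wall with $I_p=(2\sigma)^p$. Writing partial derivatives as subscripts, $\sigma^{-p}E_\e(\nabla^\perp u_\e)$ tends to
\[
\int_\Omega\eta\big(\psi_{22}^2+2\sigma^2\psi_{12}^2+\sigma^4\psi_{11}^2\big)+\frac1\eta\big|1-2c\psi_1-\sigma^2\psi_1^2-\psi_2^2\big|^{p-1}\dd y\,.
\]
If we let $\sigma\to0$ and then $N\to\infty$, the limit of this integral is at most $C\eta$, with $C$ independent of $\eta$.
\end{remark}

\section{Proof of compactness}\label{sec:compactness}

We fix $p\in[1,3]$. In the next lemma and proposition, constants depend only on $p$. We first construct the interaction kernel.

\begin{lemma}\label{lem:kernel}
For every $r\in(0,1]$ there is a smooth map $K\colon\Sp\times\Sp\to\RR^{2\times2}$ with the following properties, where $C$ is independent of $r$.
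\begin{itemize}
\item[(a)] $|K|\le C$.
\item[(b)] For every $a\in\Sp$, the columns of $K(\cdot,a)$ and the rows of $K(a,\cdot)$ are entropies with $\|\cdot\|_p\le C$.
\item[(c)] $(K_{12}-K_{21})(e^{is},e^{is'})=k(s-s')$, where $k$ is $2\pi$-periodic and
\[
k(s)-k(0)=\int_0^{|s|}\sin^3\tau\,(r^2+\sin^2\tau)^{\frac{p-4}2}\dd\tau\qquad\text{for }|s|\le\pi\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
\step{1}{Construction.} Set
\[
w(s):=\sin s\,(r^2+\sin^2s)^{\frac{p-4}2}\,,\qquad q(s):=\int_{\pi/2}^sw(\tau)\dd\tau\,,\qquad Q(s):=q(s)\sin s\,.
\]
The function $q$ is even and $q(s+\pi)=-q(s)$. Thus $Q$ is odd and $\pi$-periodic. For $0<|s|\le\frac\pi2$ we have $|w|\le C|s|^{p-3}$ and $|w'|\le C|s|^{p-4}$. Since $1\le p\le3$ and $Q''=-Q+2w\cos s+w'\sin s$, we obtain for these $s$ that
\begin{equation}\label{eq:Q bounds}
|q|\le\frac C{|s|}\,,\qquad|Q|\le C\,,\qquad|Q''|\le C|s|^{p-3}\,,\qquad\text{and}\quad|Q'|\le C\ \text{ if }p>2\,.
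\end{equation}
Only even frequencies occur in the Fourier series of $Q$. Hence there is a smooth, odd, $\pi$-periodic $R$ with $R+R''=Q$ and $\|R\|_{C^2}\le C\|Q\|_{L^\infty}\le C$. For $a=e^{is}$ and $a'=e^{is'}$ we define
\[
K(a,a'):=\big(R\,a+R'a^\perp\big)\otimes a'-\big(R'a+R''a^\perp\big)\otimes(a')^\perp\,,
\]
where $R$ and its derivatives are evaluated at $s-s'$. Property (a) is clear. Moreover, $K_{12}-K_{21}=k(s-s')$ with
\[
k(s)=(R''-R)\sin s-2R'\cos s\,,\qquad k'(s)=Q'\sin s-Q\cos s=w(s)\sin^2s\,.
\]
This proves (c).

\step{2}{Second differences of $Q$.} Fix $\phi\in\RR$ and let $D(s):=Q(\phi+s)+Q(\phi-s)-2Q(\phi)$. We claim that
\begin{equation}\label{eq:second difference}
|D(s)|\le Cs^{p-1}\qquad\text{for }0<s\le\tfrac\pi2\,.
\end{equation}
Since $Q$ is bounded and $\pi$-periodic, we may assume that $s\le\frac\pi6$ and $|\phi|\le\frac\pi2$. If $|\phi|\ge2s$, then $[\phi-s,\phi+s]$ has distance at least $s$ from $\pi\mathbb Z$, and the claim follows from the bound on $Q''$. If $|\phi|<2s$, we compare $Q$ with $q(3s)\sin(\cdot)$. For $0<|\tau|\le3s$,
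\[
|Q(\tau)-q(3s)\sin\tau|\le C|\tau|\int_{|\tau|}^{3s}\xi^{p-3}\dd\xi\le Cs^{p-1}|\tau|\int_{|\tau|}^\infty\xi^{-2}\dd\xi=Cs^{p-1}\,.
\]
The second difference of $q(3s)\sin(\cdot)$ is at most $|q(3s)|\,s^2|\sin\phi|\le Cs^2\le Cs^{p-1}$ in modulus. This proves \eqref{eq:second difference}.

\step{3}{Proof of (b).} We have $K(a',a)=-K(a,a')^T$, so it suffices to consider the columns. These are linear combinations, with coefficients in $[-1,1]$, of the entropies generated by $R(\cdot-s')$ and $R'(\cdot-s')$. By rotation invariance, it remains to bound $\|\Phi_R\|_p$ and $\|\Phi_{R'}\|_p$.

For $\Phi_R$ we use \eqref{eq:flux} with $\lambda=Q$. By \eqref{eq:Q bounds}, $|\Lambda_{\Phi_R}|\le C\theta^2$, and $|\Lambda_{\Phi_R}|\le C\theta^3$ if $p>2$. In either case $|\Lambda_{\Phi_R}|\le C\theta^p$. For $\Phi_{R'}$ we have $\lambda=Q'$ and
\[
\Lambda_{\Phi_{R'}}(e^{i\phi},\theta)=-\int_0^\theta D'(s)\sin s\dd s=-D(\theta)\sin\theta+\int_0^\theta D(s)\cos s\dd s\,.
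\]
By \eqref{eq:second difference} this is at most $C\theta^p$ in modulus.
\end{proof}

\begin{proposition}\label{prop:besov}
Let $m\in\cS(\Omega)$, and let $\zeta$ and $z$ be as in Theorem~\ref{thm:main}-i). Then
\[
\int_\Omega\zeta(y)\,|m(y+z)-m(y)|^p\dd y\le C|z|\big(H_p(m,\Omega)+\|\nabla\zeta\|_{L^1}\big)\,.
\]
\end{proposition}

\begin{proof}
We may assume that $H_p(m,\Omega)<\infty$ and, after a rotation, that $z=|z|e_1$. Let $K$ be as in Lemma~\ref{lem:kernel} and let $\rho_\e$ be a standard mollifier, with $\e$ small. Let $F^\e(x,y)$ be the convolution of $K(m(x),m(y))$ with $\rho_\e(x)\rho_\e(y)$. By Lemma~\ref{lem:kernel}(a),(b) and \eqref{def:mu},
\[
|F^\e|\le C\,,\qquad\Big|\sum_i\de_{x_i}F^\e_{i2}\Big|\le C(\mu_p*\rho_\e)(x)\,,\qquad\Big|\sum_j\de_{y_j}F^\e_{2j}\Big|\le C(\mu_p*\rho_\e)(y)\,.
\]
We use the identity
\[
\de_{x_1}(F^\e_{12}-F^\e_{21})=\sum_i\de_{x_i}F^\e_{i2}+\sum_j\de_{y_j}F^\e_{2j}-\sum_j(\de_{x_j}+\de_{y_j})F^\e_{2j}\,.
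\]
We evaluate it at $(y+\tau e_1,y)$, multiply by $\zeta(y)$, and integrate in $y$. The last sum becomes a divergence in $y$ and can be integrated by parts. Thus, for $0\le\tau\le|z|$,
\[
\Big|\frac{\mathrm d}{\mathrm d\tau}\int_\Omega\zeta(y)\,(F^\e_{12}-F^\e_{21})(y+\tau e_1,y)\dd y\Big|\le C\big(H_p(m,\Omega)+\|\nabla\zeta\|_{L^1}\big)\,.
\]
We integrate in $\tau$ and let $\e\to0$. Since $K$ is Lipschitz, $F^\e(x,y)\to K(m(x),m(y))$ whenever $x$ and $y$ are Lebesgue points of $m$. Let $\omega(y)\in[0,\pi]$ be the angle between $m(y+z)$ and $m(y)$. Dominated convergence gives
\[
\int_\Omega\zeta\,\big(k(\omega)-k(0)\big)\dd y\le C|z|\big(H_p(m,\Omega)+\|\nabla\zeta\|_{L^1}\big)\,.
\]
As $r\searrow0$, Lemma~\ref{lem:kernel}(c) shows that $k(\omega)-k(0)$ increases to $\int_0^\omega\sin^{p-1}\tau\dd\tau\ge\omega^p/C$. Since $|m(y+z)-m(y)|\le\omega(y)$, the claim follows by monotone convergence.
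\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}-i)]
By Proposition~\ref{prop:H below I}, $H_p\le I_p\le\kappa^{-1}I_f$ on $\cS_*(\Omega)$. Thus Proposition~\ref{prop:besov} yields \eqref{eq:besov}. By the Kolmogorov-Riesz theorem, a sequence with bounded energy is precompact in $L^1_{\rm loc}(\Omega)$. It is precompact in $L^1(\Omega)$ because the fields and $\Omega$ are bounded. Equation \eqref{eq:eikonal} and the uniform bound on the increments pass to the limit, which therefore belongs to $\cS_p(\Omega)$.
\end{proof}

\section{Proof of the liminf inequality}\label{sec:liminf}

The main point is that the unit ball of $\|\cdot\|_f$ contains an extremal entropy for every wall.

\begin{proposition}\label{prop:extremal}
For every wall $(\bar\nu,\bar\theta)$ there is $\Phi\in\Ent$ such that
\[
\|\Phi\|_f\le1\qquad\text{and}\qquad|\Lambda_\Phi(\bar\nu,\bar\theta)|=f(2\sin\bar\theta)\,.
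\]
\end{proposition}

\begin{proof}
By rotation invariance we may assume that $\bar\nu=e_1$. We put $\bar c:=\cos\bar\theta\in[0,1)$.

\step{1}{Lorentz transforms of the Jin-Kohn entropy.} Let $\Sigma(a):=4(a_2^3,a_1^3)$. Expanding the cubes, we get for every wall \eqref{eq:wall} that
\[
\Lambda_\Sigma(\nu,\theta)=8\sigma^3(\nu_1^4-\nu_2^4)=t^3(\nu_1^2-\nu_2^2)\,.
\]
In particular $\Sigma\in\Ent$. Lemma~\ref{lem:boost} gives
\begin{equation}\label{eq:boosted JK}
|\Lambda_{\Sigma^b}(\nu,\theta)|=t^3\,\frac{|\tilde\nu_1^2-\tilde\nu_2^2|}{|\tilde\nu|^4}\le\frac{t^3}{\sigma^2+\gamma^2(c-b\nu_1)^2}\,,
\end{equation}
with equality if $\nu=e_1$.

\step{2}{Choice of $b$.} By (A2), $h$ has a supporting line at $\bar c$ with non-positive slope. So there are $L>0$ and $b\ge0$ such that
\begin{equation}\label{eq:support}
h(c)\le L(1-bc)\quad\text{for all }c\in[0,1)\,,\qquad h(\bar c)=L(1-b\bar c)\,.
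\end{equation}
By (A1) and \eqref{eq:support}, for $c\ge\bar c$ we have
\[
\frac{L(1-bc)}{\sqrt{1-c^2}}\ge\frac{h(c)}{\sqrt{1-c^2}}\ge\frac{h(\bar c)}{\sqrt{1-\bar c^2}}=\frac{L(1-b\bar c)}{\sqrt{1-\bar c^2}}\,.
\]
The derivative of the left-hand side is $L(c-b)(1-c^2)^{-3/2}$, and it must be non-negative at $\bar c$. Hence $0\le b\le\bar c<1$. We set
\[
\Phi:=\gamma^2L^{-2}\,\Sigma^b\,.
\]

\step{3}{Walls with $c\ge b$.} For these walls $c-b\nu_1\ge c-b\ge0$. By \eqref{eq:boosted JK}, \eqref{eq:lorentz}, and \eqref{eq:support},
\begin{equation}\label{eq:small walls}
|\Lambda_\Phi(\nu,\theta)|\le\frac{t^3}{L^2(1-bc)^2}\le\frac{t^3}{h(c)^2}=f(t)\,.
\end{equation}
Both inequalities are equalities for the wall $(e_1,\bar\theta)$.

\step{4}{Walls with $c<b$.} The value $c=b$ corresponds to the size $t_b=2/\gamma$. For this value, the second inequality in \eqref{eq:small walls} reads $4\gamma^2L^{-2}\le f(t_b)/t_b$. If $c<b$, then $t>t_b$. We drop the last term in the denominator of \eqref{eq:boosted JK} and use (A1) to get
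\[
|\Lambda_\Phi(\nu,\theta)|\le\frac{\gamma^2}{L^2}\,\frac{t^3}{\sigma^2}=\frac{4\gamma^2}{L^2}\,t\le\frac{f(t_b)}{t_b}\,t\le f(t)\,.
\]
Together with Step~3, this shows that $\|\Phi\|_f\le1$.
\end{proof}

\begin{proposition}\label{prop:I below H}
For every $m\in\cS(\Omega)$ we have $I_f(m,\Omega)\le H_f(m,\Omega)$. Equality holds if $m\in\cS_*(\Omega)$.
\end{proposition}

\begin{proof}
To prove the inequality we may assume that $H_f(m,\Omega)<\infty$. Then \eqref{eq:jump part} holds by Theorem~\ref{thm:known}(a), or by the chain rule if $m\in BV_{\rm loc}$. Let $(\Phi_j)_j$ be a sequence in $\{\Phi\in\Ent:\|\Phi\|_f\le1\}$ which is dense in this set for the uniform norm. By Proposition~\ref{prop:extremal},
\[
\sup_j\big|\big(\Phi_j(m^+)-\Phi_j(m^-)\big)\cdot\nu_m\big|=f(|m^+-m^-|)\qquad\text{on }J_m\,.
\]
Therefore \eqref{def:mu} and \eqref{eq:jump part} give
\[
H_f(m,\Omega)\ge\Big(\bigvee_j|\dv\Phi_j(m)|\Big)(J_m)=\int_{J_m}f(|m^+-m^-|)\dd\cH\,.
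\]
The opposite inequality on $\cS_*(\Omega)$ is Proposition~\ref{prop:H below I}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}-ii), iii)]
In \textit{ii)} the limit $m$ belongs to $\cS(\Omega)$. By Proposition~\ref{prop:I below H} and the lower semicontinuity of $H_f$,
\[
I_f(m,\Omega)\le H_f(m,\Omega)\le\liminf_nH_f(m_n,\Omega)=\liminf_nI_f(m_n,\Omega)\,.
\]
For \textit{iii)}, part \textit{i)} shows that a minimizing sequence has a limit point in $\mathcal C\cap\cS_p(\Omega)$. This set is contained in $\cS_*(\Omega)$ because $p<3$. By \textit{ii)} the limit point is a minimizer. Every minimizer lies in $\cS_p(\Omega)$ by \eqref{eq:besov}.
\end{proof}

\section{Proof of the non-minimality of the distance function}\label{sec:convex}

In this section we prove Theorem~\ref{thm:convex}. We carve a groove of small angle $\alpha$ into one face of the graph of the distance function. The groove costs $O(\alpha^3)$ and displaces a triple junction by a length of order $\alpha^2$. The cost is chosen so that this displacement lowers the energy.

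\step{1}{The cost.} For $c_0\in[\frac9{10},1)$, define $f$ through \eqref{def:h} with
\[
h(c):=\min\{1,\ 1-3(c-c_0)\}\,.
\]
Then $\frac7{10}\le3c_0-2\le h\le1$, and (A2) holds. Condition (A1) is clear on $[0,c_0]$. On $(c_0,1)$ the logarithmic derivative of $h(c)/\sqrt{1-c^2}$ is
\[
-\frac3{h(c)}+\frac c{1-c^2}\ge-\frac{30}7+\frac{90}{19}>0\,.
\]
Thus $f$ is admissible. We fix $c_0$ so close to $1$ that $t^3\le f(t)\le(1+\delta)t^3$.

\step{2}{The angle.} Let $g(c):=f(2\sqrt{1-c^2})=8(1-c^2)^{3/2}h(c)^{-2}$. This function is smooth on $(c_0,1)$. For $c=\cos\theta\in(c_0,1)$ and $\sigma=\sin\theta$ we set
\[
G:=2c\,g(c)-2\sigma^2g'(c)-g(\cos2\theta)\,.
\]
Since $h'(c)=-3$ and $h\le1$,
\[
G\le\frac{64\,c\,\sigma^3}{h(c)^2}-\frac{96\,\sigma^5}{h(c)^3}-64\,c^3\sigma^3\,.
\]
As $c\searrow c_0$, the right-hand side tends to $32(1-c_0^2)^{5/2}(2c_0-3)<0$. We fix $\theta$ such that $c\in(c_0,1)$ and $G<0$. Note that $\theta<\frac\pi4$.

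\step{3}{The domain and the competitor.} Let
\[
d(x):=\min\big\{x_2\,,\ 1+(x_2-1)\cos2\theta-|x_1|\sin2\theta\,,\ 4-x_2\big\}\,,\qquad\Omega:=\{d>0\}\,.
\]
Then $\Omega$ is a trapezoid and $d=\dist(\cdot,\de\Omega)$ in $\Omega$. Three walls of $\nabla d$ meet at $X:=(0,1)$. They leave $X$ in the directions $(\pm\sigma,-c)$ and $e_2$. For small $\alpha>0$ we set
\[
u(x):=\min\big\{d(x)\,,\ x_2\cos\alpha+|x_1|\sin\alpha\big\}\,.
\]
This function is piecewise affine, $|\nabla u|=1$ a.e., and $0\le u\le d$ in $\overline\Omega$. The set $\{u<d\}$ is the open quadrilateral with vertices $0$, $P_+$, $X'$, $P_-$, where
\[
P_\pm:=X+\ell\,(\pm\sigma,-c)\,,\quad X':=X+\e\,e_2\,,\quad
\ell:=\frac{\sin(\alpha/2)}{\sin(\theta+\alpha/2)}\,,\quad\e:=\frac{1-\cos\alpha}{\cos\alpha-\cos2\theta}\,.
\]
Its closure meets $\de\Omega$ only at the origin, so $\nabla u$ and $\nabla d$ have the same trace on $\de\Omega$. As $\alpha\to0$, the ratios $\ell/\alpha$ and $\e/\alpha^2$ have positive finite limits.

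\step{4}{Comparison of the energies.} Passing from $d$ to $u$ removes the walls $[P_\pm,X]$ and $[X,X']$. Their total energy is
\[
2\ell\,g(c)+\e\,g(\cos2\theta)\,.
\]
The new walls are $[0,P_\pm]$, $[0,X']$, and $[P_\pm,X']$. The first three have size at most $2\alpha$ and bounded length, so their energy is $O(\alpha^3)$. Each of the last two has length
\[
|X'-P_\pm|=\ell+c\,\e+O(\alpha^3)\,.
\]
Since $u=d$ at $P_\pm$ and $X'$, the derivative of $u$ along these two walls is
\[
\hat c=\frac{c\,\ell+\e\cos2\theta}{|X'-P_\pm|}=c-\sigma^2\,\frac\e\ell+O(\alpha^2)\,.
\]
Their size is $2\sqrt{1-\hat c^2}$. Hence each of them has energy
\[
|X'-P_\pm|\,g(\hat c)=\ell\,g(c)+\e\big(c\,g(c)-\sigma^2g'(c)\big)+O(\alpha^3)\,.
\]
Adding these contributions, we obtain
\[
I_f(\nabla^\perp u,\Omega)-I_f(\nabla^\perp d,\Omega)=\e\,G+O(\alpha^3)\,.
\]
Since $G<0$ and $\e$ is of order $\alpha^2$, this is negative for small $\alpha$. The proof of Theorem~\ref{thm:convex} is complete. \qed

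\end{document}
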